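\documentclass[12pt]{iopart}
\usepackage{iopams, amsthm}
\usepackage{cite}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\En}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}

\begin{document}
\title[Causality, hyperbolicity and singularity formation]{Causality, sharp hyperbolicity criteria and singularity formation for Lagrangian theories of maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three results on Lagrangian theories of maps. First, a causal theory obeys the dominant energy condition if and only if its vacuum energy is nonnegative. Second, for strictly causal theories built from the invariants of the strain, a single number decides hyperbolicity at each state whose strain has a time-like eigenvector. When it is negative, explicit small perturbations of the data admit no solution of the nonlinear equations. We compute this number for the Skyrme model in all dimensions. Third, the massless Skyrme model in $3+1$ dimensions forms singularities. There are smooth, compactly supported data, arbitrarily small in $H^{5/2}\times H^{3/2}$, whose solution remains regularly hyperbolic until its second derivatives blow up at a single point.
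\end{abstract}

\section{Introduction}
A classical field theory can be called causal in two senses. One may ask that energy not flow faster than light, which is the \emph{dominant energy condition}. Or one may ask that the equations of motion be hyperbolic, with no signal faster than light. The Skyrme model shows that the first property does not give the second. It obeys the dominant energy condition, as Gibbons proved \cite{Gibbons}, yet Crutchfield and Bell \cite{CB} found backgrounds about which it is not hyperbolic.

Wong \cite{Wong} studied both properties for Lagrangian theories of maps, using Christodoulou's notion of regular hyperbolicity \cite{Chr}. He proved the dominant energy condition for Lagrangians that are concave, nondecreasing functions of a nonnegative potential and of the invariants of the strain, and are nonnegative at the origin. For the Skyrme model he showed that regular hyperbolicity holds when $\lambda_0<1$ and fails when $\lambda_0>1$. Here $\lambda_0$ is the infimum, over all observers, of the rate of change of the field. Regular hyperbolicity is in general only a sufficient condition for well-posedness, and ill-posedness was obtained in \cite{Wong} for the constant coefficient linear equation, in part of the range $\lambda_0>1$. The characteristics have since been described for the baby Skyrme model \cite{GG} and for static backgrounds \cite{BCLR}.

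On the dynamical side, the known results in $3+1$ dimensions point towards regularity. In corotational symmetry, Geba, Nakanishi and Rajeev \cite{GNR} proved global existence for data small in Besov spaces at the level of $H^{5/2}$. Li \cite{Li} and Geba and Grillakis \cite{GebaG} proved global regularity for large data, and Jeong \cite{Jeong} has recently obtained global well-posedness in the energy space and soliton resolution. For maps into $\mathbb{S}^2$ without symmetry there are global results near constant maps \cite{LLZ} and near geodesic solutions \cite{LZZ}. McNulty \cite{McN} constructed singularities in $5+1$ dimensions, where the quartic term is energy-supercritical. We know of no earlier construction of a singularity for the three-dimensional model.

The present paper strengthens both theorems of \cite{Wong} and supplies such a construction. Theorem \ref{thm:dec} derives the dominant energy condition from causality of the principal symbol alone, with no assumption on the form of the Lagrangian. Theorems \ref{thm:tri} and \ref{thm:nonex} show that, for strictly causal Lagrangians built from the strain invariants, failure of regular hyperbolicity is a real obstruction: beyond a borderline case it leads to non-existence of solutions. For the classical Skyrme model this covers the whole range $\lambda_0>1$ (Theorem \ref{thm:skyrme}), and existence can fail at $\lambda_0=1$ as well, even for $C^\infty$ data (Corollary \ref{cor:threshold}). Our main result, Theorem \ref{thm:blowup}, is that smooth data which begin far inside the hyperbolic regime can become singular in finite time.

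The singularity arises from parametric resonance at a point where one propagation speed tends to zero. This mechanism is due to Colombini and Spagnolo \cite{CS}, who used it for a linear equation with a prescribed coefficient. Here the oscillating coefficient has to be produced by the solution itself. We obtain it from a light-speed wave of the same system, which pumps energy into the slow waves. The outcome differs from the degeneration studied by Speck \cite{Speck}, in which hyperbolicity is lost without blowup.

Section \ref{sect:lag} fixes the setting, and Section \ref{sect:dec} treats the dominant energy condition. Section \ref{sect:rh} contains the general results on hyperbolicity, which Section \ref{sect:sk} applies to the Skyrme model. The singular solutions are built in Section \ref{sect:blow}.

\section{Lagrangian theory of maps}\label{sect:lag}
Let $(M,g)$ be a Lorentzian manifold of dimension $m+1\geq2$ and signature $(-,+,\ldots,+)$, and let $(N,h)$ be a Riemannian manifold of dimension $n$. A \emph{jet} is a point $\phi\in N$ together with a linear map $P:T_pM\to T_\phi N$, which stands for $d\phi$. We write $e_0,\ldots,e_m$ for an orthonormal frame with $e_0$ time-like, and $e^0,\ldots,e^m$ for the dual frame.

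A \emph{Lagrangian} is a function $L(\phi,P)$ of $\phi$ and of the components of $P$ in such a frame. It is defined on an open set $\Omega$ which contains all jets with $P=0$, and both $L$ and $\Omega$ are invariant under $O(1,m)$. We often suppress $\phi$. For smooth $L$ the Euler--Lagrange equations take the local form
\begin{equation}\label{eq:EL}
K^{ab}(y,\phi,\partial\phi)\,\partial_a\partial_b\phi=f(y,\phi,\partial\phi),\qquad y\in M.
\end{equation}
The matrices $K^{ab}=K^{ba}$ are symmetric, and the \emph{symbol} $K(\xi)=K^{ab}\xi_a\xi_b$ is
\[ K(\xi)(v,v)=\frac12\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}L(P+\epsilon\, v\otimes\xi). \]

\begin{defn}
$L$ is \emph{causal} if, for every jet and every time-like covector $\xi$, the set $\{v:P+v\otimes\xi\in\Omega\}$ is convex and $v\mapsto L(P+v\otimes\xi)$ is concave on it. It is \emph{strictly causal} if in addition it is smooth and $K(\xi)$ is negative definite on $\Omega$ for all time-like $\xi$.
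\end{defn}
Strict causality says that every time function of $g$ is a time function for \eref{eq:EL} in the sense of \cite{Chr}. It puts no condition on space-like $\xi$, and does not imply hyperbolicity.

The \emph{strain} of a jet is $D=g^{-1}\circ P^*h$, and $\sigma_j$ denotes the $j$th elementary symmetric function of its eigenvalues. The Cauchy--Binet formula gives
\begin{equation}\label{eq:CB}
\sigma_j=\sum_{a_1<\cdots<a_j}\pm\,|Pe_{a_1}\wedge\cdots\wedge Pe_{a_j}|^2,
\end{equation}
with the minus sign exactly when $a_1=0$. So $\sigma_j$ is concave in $Pe_0$, which means that it is causal. We have the following examples.
\begin{description}
\item[Concave nondecreasing functions of the $\sigma_j$] are causal, by composition. The function may depend on $\phi$, and may be defined only on an open convex set that is stable under increasing the $\sigma_j$. These include the Lagrangians of \cite{Wong}.
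\item[The Skyrme model] has $L=\sigma_1+\sigma_2$, and is strictly causal. Classically $M=\R^{1+3}$ and $N=\mathbb{S}^3$; the case $N=\mathbb{S}^2$ is the Faddeev model. Adding a potential does not change the symbol.
\item[Concave functions of the matrix $Pg^{-1}P^T$] are causal if they are nondecreasing in the matrix order, since this matrix is concave in $Pe_0$. They need not be functions of the $\sigma_j$.
\end{description}

\section{Dominant energy condition}\label{sect:dec}
The stress-energy tensor is $T_{ab}=\partial L/\partial g^{ab}-\frac12Lg_{ab}$. It obeys the dominant energy condition if $T(X,Y)\geq0$ for all future time-like $X$ and $Y$. The frame change $1+\epsilon X\otimes\xi$ may be applied either to $P$ or to $g^{-1}$, with the same effect on $L$. Differentiating in $\epsilon$ gives the usual identity
\begin{equation}\label{eq:T}
2\,T(X,g^{-1}\xi)=dL|_P(PX\otimes\xi)-\xi(X)L(P).
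\end{equation}

\begin{lem}\label{lem:static}
Let $L$ be continuous and causal. If the kernel of $P$ contains a time-like vector, then $P\in\Omega$ and $L(P)\geq L(0)$.
\end{lem}
\begin{proof}
Choose a frame with $Pe_0=0$ and put $P_j=\sum_{i=1}^jPe_i\otimes e^i$, so that $P_0=0$ and $P_m=P$. Suppose $P_{j-1}\in\Omega$, and consider
\[ P_j^\pm=P_{j-1}+Pe_j\otimes(e^j\pm e^0). \]
Boosts in the plane of $e_0$ and $e_j$ fix $P_{j-1}$ and multiply $e^j\pm e^0$ by arbitrary positive factors. Hence $P_{j-1}$ is a limit of Lorentz transforms of $P_j^\pm$. It follows that $P_j^\pm\in\Omega$ and $L(P_j^\pm)=L(P_{j-1})$. Now $P_j$ is the midpoint of $P_j^+$ and $P_j^-$, whose difference is $2Pe_j\otimes e^0$. By causality $P_j\in\Omega$ and $L(P_j)\geq L(P_{j-1})$.
\end{proof}

\begin{thm}\label{thm:dec}
Let $L$ be a causal Lagrangian of class $C^1$. At every jet, and for all future time-like $X$ and $Y$,
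\[ T(X,Y)\geq-\frac12L(\phi,0)\,g(X,Y). \]
Hence the dominant energy condition holds on all of $\Omega$ if and only if $L(\phi,0)\geq0$ for every $\phi\in N$.
\end{thm}
\begin{proof}
Normalise $g(X,Y)=-1$ and let $\xi=-g(Y,\cdot)$, so that $\xi(X)=1$. The jet $P-PX\otimes\xi$ annihilates $X$. By \eref{eq:T}, concavity and Lemma \ref{lem:static},
\[ 2T(X,Y)=L(P)-dL|_P(PX\otimes\xi)\geq L(P-PX\otimes\xi)\geq L(0). \]
Equality holds at $P=0$, which gives the converse.
\end{proof}

\begin{rmk}
By the first example of Section \ref{sect:lag}, this contains the theorem of \cite{Wong} on the dominant energy condition. It also shows that, among causal theories, negative vacuum energy is the only obstruction. Dubovsky, Gr\'egoire, Nicolis and Rattazzi \cite{DGNR} derived the weaker null energy condition from stability and subluminality at a single background. For nonlinear electrodynamics, Russo and Townsend \cite{RT} showed that causality implies the dominant energy condition.
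\end{rmk}

\section{Regular hyperbolicity and the Cauchy problem}\label{sect:rh}
A jet is \emph{regularly hyperbolic} if $K(\tau)$ is negative definite for some covector $\tau$, and there is a vector $X\neq0$ such that $K(\xi)$ is positive definite whenever $\xi\neq0$ and $\xi(X)=0$. Such an $X$ is called an \emph{observer}. For strictly causal $L$ the first condition is automatic.

A jet is \emph{weakly hyperbolic} with respect to $\tau$ if $\det K(\tau)\neq0$ and the roots $\omega$ of $\det K(\xi+\omega\tau)$ are real for all real $\xi$. By a theorem of G\aa rding \cite{Gar}, the same then holds with respect to every covector in the component of $\{\det K\neq0\}$ that contains $\tau$. For strictly causal $L$ the notion is therefore the same for all time-like $\tau$, and we always mean such a $\tau$.

\subsection{Energy estimates}
We use two standard facts.
\begin{description}
\item[(F1)] \cite{HKM} Consider a smooth system \eref{eq:EL} on $\R\times\R^m$ for which zero is a solution. Suppose that $K(dt)$ is negative definite and $\partial_t$ is an observer, both uniformly. Then data in $H^{j+1}\times H^j$, $j>m/2+1$, have a unique local solution, which keeps any additional smoothness. It continues as long as this norm stays bounded and the hyperbolicity stays uniform, and on compact time intervals it depends continuously on the data.
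\item[(F2)] \cite[Ch.\ 5]{Chr} Let $L$ be strictly causal, and let $\phi$ be a smooth, regularly hyperbolic solution on a truncated solid light cone. Then every $C^2$ solution with the same Cauchy data on the base agrees with $\phi$ on the cone.
\end{description}
For the energy $E[w]=\int(-w_t\cdot K^{00}w_t+w_i\cdot K^{ij}w_j)\,dx$, where subscripts denote derivatives, integration by parts gives
\begin{eqnarray}
\frac{d}{dt}E[w]=\int\Big(&&-2w_t\cdot K^{ab}w_{ab}-w_t\cdot(\partial_tK^{00}+2\partial_iK^{0i})w_t\nonumber\\
&&-2w_t\cdot(\partial_iK^{ij})w_j+w_i\cdot(\partial_tK^{ij})w_j\Big)\,dx.\label{eq:energy}
\end{eqnarray}

\subsection{Necessity of regular hyperbolicity}
Suppose that $D$ has a unit time-like eigenvector $e_0$. Complete it to an orthonormal frame of eigenvectors. The vectors $Pe_a$ are then mutually orthogonal. We put $\lambda_a=|Pe_a|$, order the frame so that $\lambda_1\leq\cdots\leq\lambda_m$, and write $Pe_a=\lambda_ae_a'$ when $\lambda_a>0$. Define
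\[ \Theta=\min\{K(k)(v,v):\ k(e_0)=0,\ |k|=|v|=1\}. \]

\begin{thm}\label{thm:tri}
Let $L=F(\phi,\sigma_1,\ldots,\sigma_{m+1})$ be strictly causal, with $F$ smooth. A jet whose strain has a time-like eigenvector is regularly hyperbolic if and only if $\Theta>0$, and weakly hyperbolic if and only if $\Theta\geq0$.
\end{thm}
\begin{proof}
For $k(e_0)=0$ write $K(\omega e^0+k)=-\omega^2A+\omega B(k)+C(k)$, where $A$ is positive definite. If $\Theta>0$, then $e_0$ is an observer. Suppose $\Theta\geq0$, and let $\omega$ be a root of the determinant with null vector $v\in\mathbb{C}^n$. Then $-\omega^2\,\bar v\cdot Av+\omega\,\bar v\cdot Bv+\bar v\cdot Cv=0$. This real quadratic has nonnegative discriminant, so $\omega$ is real.

For the converses, suppose first that $\lambda_0>0$. The jet is fixed by the simultaneous reflection of $e_0$ and $e_0'$, and so is $L$. With respect to $\R e_0'\oplus(e_0')^\perp$, therefore,
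\begin{equation}\label{eq:block}
K(\omega e^0+k)=\left(\begin{array}{cc}-a\omega^2+c(k)&\omega\, b(k)^T\\ \omega\, b(k)&-\omega^2A'+C'(k)\end{array}\right).
\end{equation}
We claim that $c(k)>0$ for $k\neq0$. Let $\sigma^{(i)}_{j-1}$ be the elementary symmetric function of the numbers $\lambda_l^2$ with $l\neq0,i$. By \eref{eq:CB}, adding $\epsilon\, e_0'\otimes k$ to $P$ changes $\sigma_j$ by $\epsilon^2\sum_ik_i^2\sigma^{(i)}_{j-1}$. Thus
\[ c(k)=\sum_ik_i^2c_i,\qquad c_i=\sum_j\frac{\partial F}{\partial\sigma_j}\,\sigma^{(i)}_{j-1}. \]
If $\lambda_i>0$, adding $\epsilon\, e_i'\otimes e^0$ changes $\sigma_j$ by $-\epsilon^2\sigma^{(i)}_{j-1}$, so $c_i=-K(e^0)(e_i',e_i')>0$. If $\lambda_i=0$, then $\partial L/\partial\lambda_0=-2\lambda_0c_i$. This derivative is negative, because $L$ is an even, strictly concave function of $\lambda_0$. The claim follows. When $\lambda_0=0$, reflection of $e_0$ alone shows that $B=0$, and the rest of the argument applies with the first row and column of \eref{eq:block} deleted.

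If $\Theta\leq0$, the claim provides nonzero $k$ and $v\perp e_0'$ with $C'(k)(v,v)\leq0$. Then $K(\xi)(v,v)\leq0$ on the plane spanned by $e^0$ and $k$. This plane meets every hyperplane, so there is no observer.

If $\Theta<0$, some $C'(k)$ has a negative eigenvalue. At $\omega=i\gamma$ with $\gamma\geq0$, the Schur complement of the upper left entry of \eref{eq:block} is the real symmetric matrix
\[ \gamma^2A'+C'(k)+\frac{\gamma^2}{a\gamma^2+c(k)}\,b(k)b(k)^T. \]
It has a negative eigenvalue at $\gamma=0$ and is positive definite for large $\gamma$. So it is singular for some $\gamma>0$, and $i\gamma$ is a non-real root.
\end{proof}

\subsection{Non-existence of solutions}
Let $\Sigma=\{t=0\}$ be space-like, in coordinates $y=(t,x)$ centred at a point $p$, and fix coordinates on $N$. If $\Theta>0$ for the jet of the data at $p$, then (F1) applies near $p$, after a change of coordinates making $\partial_t$ an observer. In particular, data of class $C^{r+m+3}$ have a local solution of class $C^r$. When $\Theta<0$, no fixed loss of derivatives suffices. The proof of this uses the method of Lax and Mizohata \cite{Lax,Miz}; the doubling of the regularity index appears, for first order systems, in work of M\'etivier \cite{Met}.

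\begin{thm}\label{thm:nonex}
Let $L$ be strictly causal. Let $(\phi_0,\phi_1)$ be smooth data for $(\phi,\partial_t\phi)$ on $\Sigma$, whose jet at $p$ is not weakly hyperbolic. There is a vector $e\in\R^n$ such that, for every integer $r\geq2$ and every $\varepsilon\neq0$, the $C^{2r-3}$ data
\[ \big(\phi_0,\ \phi_1+\varepsilon|x|^{2r-5/2}e\big) \]
admit no $C^r$ solution on any neighbourhood of $p$ in $\{t\geq0\}$.
\end{thm}
\begin{proof}
Since $K^{00}$ is invertible, Borel's lemma gives a smooth $\bar\phi$ with data $(\phi_0,\phi_1)$ that solves \eref{eq:EL} to infinite order on $\Sigma$. Let $\mathcal{L}$ be the linearisation at $\bar\phi$, and $\bar K^{ab}$ its leading coefficients. Put $\kappa=2r-5/2$, and suppose that a $C^r$ solution $\phi=\bar\phi+w$ exists. As $\kappa>r-1$, the equation forces the derivatives of $w$ of order at most $r$ to vanish at $p$. The quadratic remainder in \eref{eq:EL} is linear in $\partial^2w$, so
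\begin{equation}\label{eq:Lw}
\mathcal{L}w=O(|y|^{r-1}|y|^{r-2})=O(|y|^{2r-3}).
\end{equation}

We test this against approximate solutions of the adjoint equation. Let $\mathcal{L}_0=\bar K^{ab}(p)\partial_a\partial_b$. It has a null solution $e^{i(\omega t+\xi_0\cdot x)}v$ with $\xi_0\neq0$ real and $\mathrm{Im}\,\omega>0$. Choose $e$ with $v\cdot\bar K^{00}(p)e\neq0$. Choose $\gamma\in(0,\mathrm{Im}\,\omega)$ and a small closed ball $\mathcal{B}\not\ni0$ about $\xi_0$ such that no characteristic root over $\mathcal{B}$ has imaginary part $\gamma$.

Let $\mathcal{S}$ consist of the functions $\zeta$ on $\{t\geq0\}$ whose Fourier transform in $x$ is smooth and supported in $\mathcal{B}$, with each derivative bounded by $e^{-\gamma t}$ times a polynomial in $t$. These are Schwartz functions, and differential operators with polynomial coefficients preserve $\mathcal{S}$. Moreover $\mathcal{L}_0$ maps $\mathcal{S}$ onto itself. Indeed, after Fourier transformation it is a system of ordinary differential equations with smooth spectral projections onto the roots with $\mathrm{Im}\,\omega>\gamma$ and $\mathrm{Im}\,\omega<\gamma$. One integrates the first part from $0$ and the second from $\infty$. Applying the first projection to $(v,i\omega v)$, we also find $\zeta_0\in\mathcal{S}$ with $\mathcal{L}_0\zeta_0=0$ and $\hat\zeta_0(0,\xi)=\beta(\xi)v(\xi)$. Here $\beta\geq0$ is a bump function and $v(\xi)$ is smooth, with $v(\xi_0)=v$.

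Under the dilation $y\mapsto\mu y$, the operator $\mu^{-2}\mathcal{L}^*$ has a Taylor expansion $\sum_j\mu^{-j}\mathcal{L}_j$ with polynomial coefficients. Solve $\mathcal{L}_0\zeta_j=-\sum_{l=1}^{j}\mathcal{L}_l\zeta_{j-l}$ in $\mathcal{S}$ for $1\leq j\leq2r$. With $\chi$ a cutoff equal to one near $p$, set
\[ \zeta^\mu(y)=\chi(y)\sum_{j=0}^{2r}\mu^{-j}\zeta_j(\mu y). \]
Then $\|\mathcal{L}^*\zeta^\mu\|_{L^1}=O(\mu^{-m-2r})$ as $\mu\to\infty$. Since $w=0$ on $\Sigma$, Green's formula and \eref{eq:Lw} give
\[ \varepsilon\int_\Sigma\zeta^\mu\cdot\bar K^{00}e\,|x|^\kappa\,dx=O(\mu^{-m-2r+2})=O(\mu^{-m-\kappa-1/2}). \]
Multiplying by $\mu^{m+\kappa}$ and passing to the limit, we get $\int\zeta_0(0,x)\cdot\bar K^{00}(p)e\,|x|^\kappa dx=0$. But $\kappa$ is not an even integer, so this integral is a nonzero multiple of
\[ \int|\xi|^{-m-\kappa}\beta(\xi)\,v(\xi)\cdot\bar K^{00}(p)e\,d\xi, \]
which does not vanish if $\mathcal{B}$ is small.
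\end{proof}

\section{Hyperbolicity of the Skyrme model}\label{sect:sk}
Let $L=\sigma_1+\sigma_2$ and $n\geq2$. Take any orthonormal frame and a unit vector $v$, and let $\pi$ be the orthogonal projection onto $v^\perp$. From \eref{eq:CB},
\begin{equation}\label{eq:sksymbol}
K(e^m)(v,v)=1-|\pi Pe_0|^2+\sum_{i=1}^{m-1}|\pi Pe_i|^2.
\end{equation}
In particular, a unit time-like vector $X$ with $|PX|<1$ is an observer.

For an arbitrary jet let $\lambda_0$ be the infimum of $|PX|$ over unit time-like $X$. This agrees with the earlier definition when $D$ has a time-like eigenvector. If it has none, then $\lambda_0=0$. To see this, note that the infimum is not attained, since a minimiser would be an eigenvector. So the directions of a minimising sequence accumulate at a future null vector $\ell$ with $P\ell=0$. For future time-like $X$, normalising $X+s\ell$ and letting $s\to\infty$ gives $\lambda_0=0$.

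\begin{thm}\label{thm:skyrme}
Consider the Skyrme model with $m\geq1$ and $n\geq2$, with or without a potential. Jets whose strain has no time-like eigenvector are regularly hyperbolic. For all other jets,
\[ \Theta=1+\lambda_1^2+\cdots+\lambda_{m-2}^2-\lambda_0^2, \]
where the sum $\lambda_1^2+\cdots+\lambda_{m-2}^2$ is empty if $m\leq2$. If $m\leq2$ or $n\leq3$, a jet is therefore
\begin{enumerate}
\item regularly hyperbolic when $\lambda_0<1$;
\item weakly but not regularly hyperbolic when $\lambda_0=1$;
\item not weakly hyperbolic when $\lambda_0>1$, and then Theorem \ref{thm:nonex} applies.
\end{enumerate}
\end{thm}
\begin{proof}
The first statement has just been shown. Let $e_0$ be a time-like eigenvector and $k$ a unit covector with $k(e_0)=0$. Apply \eref{eq:sksymbol} in a frame whose last covector is $k$. We have $|\pi Pe_0|\leq\lambda_0$. The sum in \eref{eq:sksymbol} is at least the sum of all but the largest of the eigenvalues of $P^*h$ on $e_0^\perp\cap\ker k$. By interlacing, this is at least $\lambda_1^2+\cdots+\lambda_{m-2}^2$. Both bounds are attained in the frame of eigenvectors, with $k=e^m$ and $v=e_{m-1}'$. If $m=1$ or $\lambda_{m-1}=0$, take instead any unit $v\perp Pe_0$.

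If $n\leq3$ and $\lambda_0>0$, at most two of $\lambda_1,\ldots,\lambda_m$ are nonzero, so $\Theta=1-\lambda_0^2$. Theorem \ref{thm:tri} completes the proof.
\end{proof}

Case (i) and the failure of regular hyperbolicity in case (iii) are due to Wong \cite{Wong} when $m=n=3$. For larger targets, such as $SU(3)$, the threshold is instead $\lambda_0^2=1+\lambda_1^2$ in three space dimensions.

\section{Singularity formation for the Skyrme model}\label{sect:blow}
From now on $M=\R^{1+3}$, $N=\mathbb{S}^n\subset\R^{n+1}$ with $n\geq2$, and $L=\sigma_1+\sigma_2$. By \eref{eq:sksymbol}, $\partial_t$ is an observer wherever $|\partial_t\phi|<1$. We place the singularity at the origin $(t,x)=(0,0)$.

\begin{thm}\label{thm:blowup}
For every $\varepsilon>0$ and every integer $j\geq0$ there are $T>0$ and a map $\phi\in C^1([-T,0]\times\R^3;\mathbb{S}^n)$, equal to a constant $o$ outside a compact set, with the following properties.
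\begin{enumerate}
\item Away from the origin, $\phi$ is a smooth solution of the Skyrme equations with $|\partial_t\phi|<1$. In particular it is regularly hyperbolic there.
\item At $t=-T$ the pair $(\phi-o,\partial_t\phi)$ has norm less than $\varepsilon$, both in $H^{5/2}\times H^{3/2}$ and in $C^j\times C^j$.
\item $\|\partial^2\phi(t,\cdot)\|_{L^\infty}\to\infty$ as $t\to0^-$.
\end{enumerate}
No $C^2$ solution on $[-T,0]\times\R^3$ has the same data at $t=-T$.
\end{thm}
The last assertion follows from (i), (iii) and (F2).

\subsection{The background}
Since $\mathbb{S}^2$ is the fixed point set of an isometry of $\mathbb{S}^n$, we may take $n=2$. Write
\[ \phi=(\sqrt H\cos u,\sqrt H\sin u,z),\qquad H=1-z^2, \]
and let $\ip{\cdot}{\cdot}$ be the Minkowski product. Then $|\partial_t\phi|^2=Hu_t^2+H^{-1}z_t^2$ and
\[ L=H\ip{du}{du}+H^{-1}\ip{dz}{dz}+\ip{du}{du}\ip{dz}{dz}-\ip{du}{dz}^2. \]
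The Euler--Lagrange equations for $\Phi=(u,z)$ are
\begin{eqnarray}
\alpha^{ab}u_{ab}+\beta^{ab}z_{ab}=2z\ip{du}{dz},\label{eq:u}\\
\beta^{ab}u_{ab}+\gamma^{ab}z_{ab}=-z\ip{du}{du}-zH^{-2}\ip{dz}{dz},\label{eq:z}
\end{eqnarray}
where
\begin{eqnarray*}
\alpha^{ab}=(H+\ip{dz}{dz})g^{ab}-z^az^b,\\
\beta^{ab}=\frac12(u^az^b+u^bz^a)-\ip{du}{dz}g^{ab},\\
\gamma^{ab}=(H^{-1}+\ip{du}{du})g^{ab}-u^au^b.
\end{eqnarray*}
Where $z$ vanishes identically, the system reduces to $\Box u=0$; these are the geodesic solutions of \cite{LZZ}. Along any smooth solution, \eref{eq:z} can be read as a linear homogeneous equation for $z$ with principal part $\gamma^{ab}$. The support of $z$ therefore spreads at the speed determined by $\gamma^{ab}$, which is small when $du$ is close to $dt$.

For $\eta>0$ let $q(\sigma)=\eta e^{1/\sigma}$ for $\sigma<0$ and $q(\sigma)=0$ for $\sigma\geq0$. Put $Q(\sigma)=\int_0^\sigma q$.

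\begin{lem}\label{lem:bg}
Given $\varepsilon$ and $j$, there are $\eta,r_0,T>0$ and a solution $\bar u$ of $\Box\bar u=0$ with $C_c^\infty$ data such that:
\begin{enumerate}
\item $\bar u=t-\sum_{i,\pm}Q(t\pm x_i)$ for $|t|+|x|\leq r_0$;
\item $|\bar u_t|<1$ on $\{t\leq0\}$, except at the origin;
\item $(\bar u,\bar u_t)$ at $t=-T$ has norm less than $\varepsilon$ in $H^{5/2}\times H^{3/2}$ and in $C^j\times C^j$.
\end{enumerate}
\end{lem}
\begin{proof}
Take an even $F\in C_c^\infty(\R)$ with $-\frac12\leq F''\leq1$, such that $\{F''=1\}$ is an interval $[-r_0,r_0]$ with $r_0>0$. This class of functions is convex and is preserved by $F\mapsto l^{-2}F(l\,\cdot)$. As $l\to\infty$ these rescalings tend weakly to zero in $H^{5/2}(\R)$. By Mazur's lemma we may assume that $\|F\|_{H^{5/2}}$ is as small as we like. The radial wave
\[ u^0=\frac{F(t+|x|)-F(t-|x|)}{2|x|} \]
has $H^{5/2}\times H^{3/2}$ norm at most $C\|F\|_{H^{5/2}}$ at all times, and equals $t$ for $|t|+|x|\leq r_0$. Its time derivative is the mean of $F''$ over $[t-|x|,t+|x|]$. So $-\frac12\leq u_t^0\leq1$ everywhere, and $u_t^0\leq1-c$ for $|t|+|x|\geq2r_0$, with $c>0$.

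Let $u^1$ be a free wave with $C_c^\infty$ data that equals $\eta^{-1}\sum Q(t\pm x_i)$ for $|t|+|x|\leq2r_0$; it can be chosen independent of $\eta$. In this region $u^1_t>0$ for $t\leq0$, except at the origin. Also $u^1_t$, and the Sobolev norms of $u^1$, are bounded for all time. Take $\bar u=u^0-\eta u^1$ with $\eta$ small. The $C^j$ bound holds for large $T$ by dispersive decay.
\end{proof}

We fix this background and write $\bar\Phi=(\bar u,0)$. The main step is the following.

\begin{prop}\label{prop:block}
Let $r>0$ be sufficiently small. For all large integers $\Lambda$ there is a smooth solution $\Phi_\Lambda=(u,z)$ on $[-r,0]\times\R^3$ such that:
\begin{enumerate}
\item $\Phi_\Lambda=\bar\Phi$ for $|x|\geq5r$, and also in a neighbourhood of the origin;
\item $|\partial_t\phi|<1$ except at the origin;
\item as $\Lambda\to\infty$, $\Phi_\Lambda\to\bar\Phi$ in $C^1$, and in $C^\infty$ outside every neighbourhood of the origin;
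\item there are points $x_\Lambda\to0$ with $|\partial_{x_1}^2z(0,x_\Lambda)|\to\infty$.
\end{enumerate}
\end{prop}
The proof takes up the next three subsections. Constants may depend on the background, on $r$ and on the number of derivatives taken, but not on $\Lambda$.

\subsection{The pump}
Set
\begin{eqnarray*}
\delta=\Lambda^{-1/2},\qquad \epsilon^2=q(-\delta)=\eta e^{-\sqrt\Lambda},\qquad \nu=\exp(\Lambda^{1/4}),\\
S=3\pi\Lambda/4,\qquad \tau=S/\nu,\qquad x_*=(\delta,0,0).
\end{eqnarray*}
In the list $\Lambda,\ \nu,\ \epsilon^{-1},\ 2^\Lambda$, each entry eventually exceeds every fixed power of the one before.

Consider the step function that equals $1$ on the intervals $(\frac{3\pi}4l+\frac\pi4,\frac{3\pi}4(l+1))$, $0\leq l<\Lambda$, and equals $4$ elsewhere. Let $\rho(s)$ be its mollification at scale $\Lambda^{-2}$. Then $1\leq\rho\leq4$, $|\rho^{(l)}|\leq C_l\Lambda^{2l}$, and $\rho=4$ for $s\leq\pi/8$. Define
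\[ G(s)=\exp\Big(\frac12\int_0^s(\rho'/\rho)_+\Big). \]
Since $\rho$ rises from $1$ to $4$ just $\Lambda$ times, $G(S)\leq2^\Lambda$.

For a solution of $a''+\rho a=0$, the quantity $(a'^2+\rho a^2)^{1/2}$ grows between $s'$ and $s$ by at most the factor $G(s)/G(s')$. The point of our choice of $\rho$ is that this bound is essentially attained. Over each period of length $3\pi/4$ the transfer matrix for $(a,a')$ is $\mathrm{diag}(-2,-\frac12)+O(\Lambda^{-2})$. Hence the solution with $a(0)=1$, $a'(0)=0$ satisfies
\begin{equation}\label{eq:growth}
|a(S)|=2^\Lambda\big(1+O(\Lambda^{-1})\big).
\end{equation}

We insert $\rho$ into one of the six plane waves of the background. Let $\chi$ be a cutoff with uniformly bounded derivatives, equal to $1$ on $[-1,S+1]$ and supported in $[-2,S+2]$. With $\theta=\nu(\sigma+\delta+\tau)$, put
\[ q_\Lambda(\sigma)=(1-\chi(\theta))\,q(\sigma)+\frac12\epsilon^2\chi(\theta)\rho(\theta),\qquad Q_\Lambda(\sigma)=\int_0^\sigma q_\Lambda. \]
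Where $\chi(\theta)\neq0$ we have $|\sigma+\delta|\leq C\Lambda/\nu$, and so $q(\sigma)=(1+o(1))\epsilon^2$. Therefore $q/3\leq q_\Lambda\leq3q$. Also $Q_\Lambda-Q\to0$ in $C^\infty$, and $Q_\Lambda=Q$ on $(-\delta/2,\infty)$.

Multiply the data of $(Q-Q_\Lambda)(t-x_1)$ at $t=0$ by a fixed cutoff, equal to $1$ for $|x|\leq3r$ and supported in $|x|\leq4r$. Let $U$ be the sum of $\bar u$ and the free wave with these data. On the cylinder $\mathcal{C}=[-r,0]\times\{|x|\leq2r\}$, $U$ is given by the formula of Lemma \ref{lem:bg}(i) with $Q(t-x_1)$ replaced by $Q_\Lambda(t-x_1)$. Writing $b=1-U_t$ and $|x|_\infty=\max_i|x_i|$, we have on $\mathcal{C}$
\begin{equation}\label{eq:b}
|\nabla U|\leq b,\qquad \frac13q(t-|x|_\infty)\leq b\leq8\,q(t-|x|_\infty).
\end{equation}
In particular $b$ is small when $r$ is. Outside $\mathcal{C}$, $|\bar u_t|$ is bounded away from $1$. It follows that $(U,0)$ has properties (i)--(iii) of Proposition \ref{prop:block}.

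Now let
\[ \kappa=\nu^{-1/2},\qquad a_0=\kappa\,2^{-\Lambda}, \]
and fix $\zeta\in C_c^\infty(\{|y|<1\})$ whose Fourier transform does not vanish at $(1,0,0)$. We seek $\Phi_\Lambda=(U+v,z)$ with the following data at $t=-\tau$:
\begin{equation}\label{eq:seed}
v=v_t=z_t=0,\qquad z=\epsilon^2\nu^{-1}a_0\,\zeta\big(\nu(x-x_*)/\epsilon\big).
\end{equation}
We solve forwards to $t=0$ and backwards to $t=-r$.

\subsection{Amplification}\label{sect:amp}
For $-\tau\leq t\leq0$ use the variables
\[ s=\nu(t+\tau)\in[0,S],\qquad y=\nu(x-x_*)/\epsilon,\qquad (v,z)=\epsilon^2\nu^{-1}(V,Z). \]
Write $W=(V,Z)$ and $\W=(\partial_{s,y}W,\ \nu^{-1}Z)$.

\emph{The rescaled equations.} Consider the region $|y|\leq20\Lambda$. There the wave $q_\Lambda(t-x_1)$ equals $\frac12\epsilon^2\rho(s-\epsilon y_1)$. The wave $q(t+x_1)$ vanishes. The other four have arguments $O(\Lambda/\nu)$, so they and their derivatives are $O(e^{-c\nu/\Lambda})$. Hence
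\begin{eqnarray*}
u_t=1-\frac12\epsilon^2\big(\rho(s)+d_0-2V_s\big),\qquad &\nabla_xu=\epsilon(d+\nabla_yV),\\
z_t=\epsilon^2Z_s,&\nabla_xz=\epsilon\nabla_yZ,
\end{eqnarray*}
where $d_0$ and $d$ come from $U$ and are $O(\epsilon^{1/2})$, as are all their derivatives in $(s,y)$.

In the original coordinates the coefficients of \eref{eq:u} and \eref{eq:z} are
\begin{eqnarray*}
\fl \alpha^{00}=-H-|\nabla z|^2,\quad \alpha^{0i}=z_tz_i,\quad \alpha^{ij}=(H-z_t^2+|\nabla z|^2)\delta_{ij}-z_iz_j,\\
\fl \beta^{00}=\nabla u\cdot\nabla z,\quad \beta^{0i}=-\frac{u_tz_i+z_tu_i}2,\quad \beta^{ij}=(u_tz_t-\nabla u\cdot\nabla z)\delta_{ij}+\frac{u_iz_j+u_jz_i}2,\\
\fl \gamma^{00}=-H^{-1}-|\nabla u|^2,\quad \gamma^{0i}=u_tu_i,\quad \gamma^{ij}=(H^{-1}-u_t^2+|\nabla u|^2)\delta_{ij}-u_iu_j.
\end{eqnarray*}
They form the symmetric $2\times2$ matrices $K^{ab}$. Dividing the equations by $\nu\epsilon^2$, we obtain
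\begin{equation}\label{eq:scaled}
\fl -W_{ss}+\mathrm{diag}(\epsilon^{-2},\rho(s))\,\Delta_yW+R^{ab}(s,y,\W)\,W_{ab}=\nu^{-1}F(s,y,\W),
\end{equation}
where the derivatives are in $(s,y)$ and
\[ \fl R^{00}=K^{00}+1,\qquad R^{0i}=\epsilon^{-1}K^{0i},\qquad R^{ij}=\epsilon^{-2}K^{ij}-\mathrm{diag}(\epsilon^{-2},\rho)\,\delta_{ij}. \]
The two components of $F$ are
\begin{eqnarray*}
F_1=\epsilon^{-2}\big(2z\ip{du}{dz}-(\alpha^{ab}-g^{ab})U_{ab}\big),\\
F_2=-\epsilon^{-2}\big(z\ip{du}{du}+zH^{-2}\ip{dz}{dz}+\beta^{ab}U_{ab}\big),
\end{eqnarray*}
written in the original coordinates. In these, $U_{ab}=O(\epsilon^2\nu\Lambda^2)$, while $\alpha^{ab}-g^{ab}$ and $\beta^{ab}$ carry a factor $\epsilon$. Substituting the expressions above, we read off two facts.
\begin{itemize}
\item For $|\W|\leq1$, the functions $R^{ab}$ and $F$ and all their derivatives are bounded uniformly in $\Lambda$. Indeed $\rho$ enters them only with a positive power of $\epsilon$.
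\item At $\W=0$, $F$ vanishes, and $R^{ab}$ is $O(\epsilon^{1/2})$ together with its derivatives in $(s,y)$.
\end{itemize}

Multiply $R^{ab}$ and $F$ by a cutoff that equals $1$ for $|y|\leq10\Lambda$ and is supported in $|y|\leq20\Lambda$. This gives a system on all of $\R^3$, uniformly hyperbolic as long as $\W$ is small. Its second equation is still linear and homogeneous in $Z$, with speed at most $3$. So $Z$ stays supported in $|y|\leq1+3S<10\Lambda$. Off the support of $Z$, both the modified and the original system reduce to $\Box v=0$. A small solution of the modified system therefore solves the original one.

\emph{The upper bound.} Let $\Gamma^I=(\Lambda^{-4}\partial_s)^{I_0}\partial_y^{I'}$, and let $E$ be the energy of the full operator on the left of \eref{eq:scaled}. Put
\[ \En^2=\sum_{|I|\leq6}\Big(E[\Gamma^IW]+\|\nu^{-1}\Gamma^IZ\|_{L^2}^2\Big). \]
We commute with time derivatives as well as space derivatives, as in the bounded derivative method for problems with two time scales \cite{BK}. For small $\W$, the energy $E[W]$ is comparable to $\int(V_s^2+\epsilon^{-2}|\nabla V|^2+Z_s^2+|\nabla Z|^2)$. So $C\En$ bounds $\Gamma^I\W$ in $L^2$ for $|I|\leq6$, and in $L^\infty$ for $|I|\leq4$.

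We first check that $\En(0)\leq Ca_0$. The derivatives of $W$ at $s=0$ are computed from \eref{eq:scaled} and are supported in $|y|\leq1$. They differ by $O(\epsilon^{-C}a_0^2)$ from those for the system linearised at $W=0$. In the linearised system $V=0$, since \eref{eq:u} has no term linear in $z$. The linearised equation for $Z$ has bounded coefficients near $s=0$, where $\rho$ is constant. Since $\epsilon^{-C}a_0\to0$, the bound follows.

Assume now that $\En\leq\nu^{-1/4}$, and apply \eref{eq:energy} to each $\Gamma^IW$. The constant coefficient $\epsilon^{-2}$ contributes nothing. The remaining terms in $\frac{d}{ds}\En^2$ are as follows.
\begin{enumerate}
\item The terms $\int\rho'|\nabla\Gamma^IZ|^2$ sum to at most $(\rho'/\rho)_+\En^2+C\Lambda^2(\En+\epsilon^{1/2})\En^2$.
\item The commutator $[\Gamma^I,\rho]\Delta Z$ is a sum of terms in which some $l\geq1$ of the factors $\Lambda^{-4}\partial_s$ fall on $\rho$. Each is $O(\Lambda^{-2})$ times a derivative $\Gamma^J\nabla Z$ with $|J|\leq|I|$. The contribution is at most $C\Lambda^{-2}\En^2$.
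\item The derivatives of $R^{ab}$ in \eref{eq:energy}, and the commutators $[\Gamma^I,R^{ab}]W_{ab}$, contribute at most $C\Lambda^4(\En+\epsilon^{1/2})\En^2$. Here $\Lambda^4$ converts one $\partial_s$ into a $\Gamma$. In each product at most one factor $\W$ carries more than four derivatives, and the others are estimated in $L^\infty$.
\item The right side of \eref{eq:scaled} and the norms of $\nu^{-1}\Gamma^IZ$ contribute at most $C\nu^{-1}\En^2$.
\end{enumerate}
Thus $\En'\leq\big(\frac12(\rho'/\rho)_++C\Lambda^{-2}\big)\En$. Since $S\leq3\Lambda$, we get
\begin{equation}\label{eq:upper}
\En(s)\leq Ca_0G(s)\leq C\kappa.
\end{equation}
This improves the assumption. By (F1) the solution is smooth, and satisfies \eref{eq:upper}, on all of $[0,S]$.

\emph{The lower bound.} By \eref{eq:scaled} and \eref{eq:upper}, the function $Z_{ss}-\rho\Delta Z$ has $L^2$ norm at most $C\Lambda^4\kappa\,a_0G(s)$. It is supported in $|y|\leq10\Lambda$, so its $L^1$ norm is at most $C\Lambda^6\kappa\,a_0G(s)$. Let $a(s)$ be the Fourier transform of $Z(s,\cdot)$ at $(1,0,0)$. Then
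\[ |a''+\rho a|\leq C\Lambda^6\kappa\,a_0G(s),\qquad a(0)=a_0\hat\zeta(1,0,0),\qquad a'(0)=0. \]
Duhamel's formula and \eref{eq:growth} give $|a(S)|\geq c\kappa-C\Lambda^7\kappa^2\geq c\kappa/2$. On the other hand,
\[ |a(S)|\leq\|\partial_{y_1}^2Z(S)\|_{L^1}\leq C\Lambda^3\|\partial_{y_1}^2Z(S)\|_{L^\infty}. \]
Since $\partial_{x_1}^2z=\nu\,\partial_{y_1}^2Z$, we conclude that
\[ \|\partial_{x_1}^2z(0,\cdot)\|_{L^\infty}\geq c\,\nu^{1/2}\Lambda^{-3}\to\infty. \]
This proves (iv) of Proposition \ref{prop:block}.

For $-\tau\leq t\leq0$, the function $\Box v$ is supported within the support of $z$. So $(v,z)$ is supported in $|x-x_*|\leq2\tau$. These sets avoid the origin and shrink to it as $\Lambda\to\infty$. On them $b\geq\epsilon^2/4$ by \eref{eq:b}, whereas \eref{eq:upper} gives
\[ |v_t|+|z_t|+|z|\leq C\kappa\epsilon^2,\qquad |\nabla v|+|\nabla z|\leq C\kappa\epsilon. \]
Hence $|\partial_t\phi|<1$ there, and (i)--(iii) hold for $t\geq-\tau$.

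\subsection{The backward evolution}
We return to the coordinates $(t,x)$ and solve backwards from $t=-\tau$, with $w=(v,z)$. Equations \eref{eq:u} and \eref{eq:z} read
\begin{equation}\label{eq:back}
\fl \big(\mathrm{diag}(g^{ab},\bar\gamma^{ab})+\tilde R^{ab}\big)w_{ab}=\big(0,\ -U^aU_{ab}z^b-\ip{dU}{dU}z\big)+\tilde F,
\end{equation}
where $\bar\gamma^{ab}$ is $\gamma^{ab}$ evaluated at $(U,0)$. The symmetric matrices $\tilde R^{ab}$ vanish to first order in $(z,\partial w)$, and $\tilde F$ vanishes to second order. All coefficients have derivatives bounded uniformly in $\Lambda$, because $U\to\bar u$ in $C^\infty$. On $\mathcal{C}$, the eigenvalues of $(\bar\gamma^{ij})$ lie between $b$ and $2b$.

By (F2), $w$ is supported in the cone $\{|x-x_*|\leq|t|\}\subset\mathcal{C}$. On this cone $|t|+|x|_\infty\geq\max(\delta,|t|)$, so $b\geq\epsilon^2/3$ by \eref{eq:b}. Fix $J\geq6$. Let $E$ be the energy of the operator on the left of \eref{eq:back}, and put
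\[ \En^2=\sum_{|I|\leq J}\Big(E[\partial^Iw]+\|\partial^Iw\|_{L^2}^2\Big), \]
with all space-time derivatives included. The second term plays the same role as in Oleinik's estimates for weakly hyperbolic equations \cite{Ole}. We work under the assumption that $\En\leq2^{-\Lambda/2}$ and that $\tilde R^{ab}$ is $o(\epsilon^2)$. Then $E[w]$ is comparable to $\int(|\partial v|^2+z_t^2+b|\nabla z|^2)$, and
\begin{equation}\label{eq:crude}
\|\partial\partial^Iw\|_{L^2}\leq C\epsilon^{-1}\En\qquad(|I|\leq J).
\end{equation}
By Sobolev embedding, the assumption on $\tilde R^{ab}$ is thus recovered from the one on $\En$. Also $|\partial_t\phi|<1$, uniformly for each $\Lambda$.

The essential point is that $z$ does not meet the oscillating part of $U$. The speed of \eref{eq:z} is at most $C\sqrt b\leq\frac12$ if $r$ is small. So on the support of $z$ we have $|x-x_*|\leq\epsilon/\nu+\frac12|t+\tau|$, and the phase $\theta$ of $q_\Lambda(t-x_1)$ satisfies
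\[ \theta=\nu(t+\tau)-\nu(x_1-\delta)\leq\epsilon-\frac12\nu|t+\tau|. \]
In this range $\rho(\theta)=4$, so $|q_\Lambda'|\leq C\nu b$ wherever $\chi(\theta)\neq0$. Moreover $\chi(\theta)=0$ once $|t+\tau|\geq5/\nu$. For the unmodified waves, $|q'(\sigma)|=q(\sigma)/\sigma^2$ increases with $|\sigma|$ on $(-\frac12,0)$. Together with \eref{eq:b}, this shows that on the support of $z$
\[ |\partial^2U|\leq\mu(t)\,b,\qquad \mu(t)=\frac{C}{\max(\delta,|t|)^2}+C\nu\,\mathbf{1}_{\{|t+\tau|\leq5/\nu\}}. \]
Note that $\int_{-r}^{-\tau}\mu\,dt\leq C/\delta=C\sqrt\Lambda$.

Apply \eref{eq:energy} to each $\partial^Iw$. The derivatives of $\bar\gamma^{ab}$ are $O(\mu b)$ on the support of $z$, so they contribute at most $C\mu\En^2$. In the differentiated equation, each linear term with $|I|+1$ derivatives of $z$ has a coefficient that is $O(|\partial^2U|)=O(\mu b)$. These terms also contribute at most $C\mu\En^2$. The other linear terms have bounded coefficients and at most $|I|$ derivatives of $z$, and contribute at most $C\En^2$. By \eref{eq:crude}, the nonlinear terms contribute at most $C\epsilon^{-3}\En^3\leq C\En^2$. Hence $|\En'|\leq C(1+\mu)\En$.

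From \eref{eq:seed} and the equation, $\En(-\tau)\leq\epsilon^{-C}2^{-\Lambda}$. Therefore
\[ \En(t)\leq\epsilon^{-C}e^{C\sqrt\Lambda}\,2^{-\Lambda}, \]
which improves the assumption for large $\Lambda$. By (F1) the solution exists down to $t=-r$. As $J$ was arbitrary, $w\to0$ in $C^\infty$ on $[-r,-\tau]\times\R^3$. The forward and backward solutions have the same data on the non-characteristic surface $t=-\tau$, so they join smoothly. This proves Proposition \ref{prop:block}.

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem \ref{thm:blowup}]
We construct smooth, compactly supported solutions $\Phi^l$ on $[-T,0]\times\R^3$, starting from $\Phi^0=\bar\Phi$. Each equals $\bar\Phi$ near the origin, and its map $\phi^l$ satisfies $|\partial_t\phi^l|<1$ except at the origin.

Given $\Phi^l$, choose a small $r<T$ such that $\Phi^l=\bar\Phi$ on $[-r,0]\times\{|x|\leq6r\}$, and replace it there by $\Phi_\Lambda$. This gives a smooth solution on $[-r,0]\times\R^3$. As $\Lambda\to\infty$, its data at $t=-r$ converge in $C_c^\infty$ to those of $\Phi^l$. On $[-T,-r]$ the solution $\Phi^l$ is uniformly hyperbolic. By (F1), for large $\Lambda$ the new solution extends to $t=-T$ and is as close to $\Phi^l$ there as we wish.

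Let $\Phi^{l+1}$ be this solution, and let $p_{l+1}=(0,x_\Lambda)$. Let $A_l=\{|t|+|x|\geq\varrho_l\}$, where $\varrho_l$ decreases to zero and is so small that $A_l$ contains $p_1,\ldots,p_l$ and the slice $t=-T$. Given $\varepsilon'\in(0,1)$, we take $\Lambda$ so large that
\begin{eqnarray*}
\|\Phi^{l+1}-\Phi^l\|_{C^1}+\|\Phi^{l+1}-\Phi^l\|_{C^{l+j+3}(A_l)}\leq2^{-l-1}\varepsilon',\\
1-|\partial_t\phi^{l+1}|\geq(1-2^{-l-1})(1-|\partial_t\phi^l|)\quad\mbox{on }A_l,\\
|\partial_{x_1}^2z^{l+1}(p_{l+1})|\geq l+2,\qquad |p_{l+1}|\leq2^{-l}.
\end{eqnarray*}
By (F2), all the $\Phi^l$ are supported in one compact set.

The sequence converges in $C^1$, and in $C^\infty$ away from the origin. Its limit satisfies (i), because $\prod_l(1-2^{-l-1})>0$. The data of the limit at $t=-T$ are within $\varepsilon'$ of those of $\bar\Phi$ in $C^{j+3}\times C^{j+2}$. So (ii) follows, with $o=(1,0,0)$, from Lemma \ref{lem:bg} applied with a smaller $\varepsilon$ and the standard composition and product estimates in $H^{5/2}(\R^3)$. Finally $|\partial_{x_1}^2z(p_l)|\geq l$ for every $l$, and the limit is smooth near each $p_l$. This gives (iii).
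\end{proof}

The same construction settles the borderline case of Theorem \ref{thm:skyrme}.

\begin{cor}\label{cor:threshold}
There are $C^\infty$ data for the Skyrme model on $\R^3$, with $|\partial_t\phi|\leq1$ and hence weakly hyperbolic at every point, that admit no $C^2$ solution on any neighbourhood of the origin in $\{t\geq0\}$.
\end{cor}
\begin{proof}
The iteration above works for every $T>0$, and gives singular solutions $\Phi$ whose data at $t=-T$ are arbitrarily close to those of $\bar\Phi$ in any $C^j$. For $T=4^{-l}$ with $l$ large, define data for $(u,z,u_t,z_t)$ by
\[ \fl (0,0,1,0)+\chi_1\cdot(\bar u+T,\,0,\,\bar u_t-1,\,0)\big|_{t=-T}+\chi_2\cdot(\Phi-\bar\Phi,\,\Phi_t-\bar\Phi_t)\big|_{t=-T}. \]
Here $\chi_1$ and $\chi_2$ are cutoffs at scale $T$, equal to $1$ on the balls of radii $3T$ and $2T$, and supported in the balls of radii $4T$ and $3T$, respectively.

Since $\bar u-t$ vanishes to infinite order at the origin, the second term is smaller than every power of $T$ in every $C^j$. Choose $\Phi$ so that the third term is less than $2^{-l}$ in $C^l$, and small enough to preserve $|\partial_t\phi|<1$ for $|x|\leq3T$. Then $|\partial_t\phi|\leq1$ everywhere.

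Translate the $l$th perturbation of $(0,0,1,0)$ to the point $(2^{-l},0,0)$, and add them all. Their supports are disjoint, and the resulting data are smooth. They are weakly hyperbolic by \eref{eq:sksymbol} and the first step in the proof of Theorem \ref{thm:tri}. On the $l$th ball of radius $2\cdot4^{-l}$ they agree, up to a rotation of the target, with the data of a solution that becomes singular at the centre after time $4^{-l}$. By (F2), no solution can be $C^2$ near the origin.
\end{proof}

\begin{rmk}
No Sobolev index above $5/2$ can be reached by this mechanism from small data, as far as the background is concerned: a free wave that is small in $H^\sigma\times H^{\sigma-1}$ with $\sigma>5/2$ has $|\bar u_t|$ small for all time.
\end{rmk}

\begin{rmk}
The solutions of Theorem \ref{thm:blowup} are specially prepared, and we do not claim that the blowup is stable. Their first derivatives stay bounded, and the construction uses the absence of a mass term. We leave open whether the three-dimensional model can form a singularity while $\lambda_0$ stays bounded away from $1$.
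\end{rmk}

\end{document}
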